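\documentclass[3p,12pt]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\D{\mathcal{D}}
\def\eps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\td{{\rm d}}
\numberwithin{equation}{section}

\journal{}
\begin{document}

\begin{frontmatter}
\title{Unconditional uniqueness for the cubic Schr\"odinger equation at optimal regularity on $\T^2$, $\T^3$ and $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the cubic Schr\"odinger equation for solutions that are only known to take values in $H^{d/6}$, the largest Sobolev space on which the nonlinearity is a distribution. We show that every such solution obeys a Strichartz estimate, provided, when $d=3$, that it is continuous in time. The estimate is reached by an iteration in which each step doubles the time during which a dyadic block is controlled. In dimension three the iteration is started by a maximal function bound in a Besov space of negative order. It follows that solutions are unique in $L^\infty_tH^{1/3}(\T^2)$ and in the scaling-critical classes $C_tH^{1/2}(\T^3)$ and $C_t\dot H^{1/2}(\R^3)$. The data are arbitrary, the nonlinearity may have either sign, and the tori may be irrational. This settles Kato's unconditional uniqueness problem for the cubic equation in the cases that had remained open.
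\end{abstract}
\end{frontmatter}

\section{Introduction}

Is a solution of a dispersive equation determined by its initial value when nothing is known about it beyond its Sobolev regularity? The question goes back to Kato \cite{Kato}. We examine it for the problem
\begin{equation}\label{eq:problem}
\left\{
\begin{array}{l}
iu_t+\Delta u=\mu|u|^2u,\quad (t,x)\in[0,T_0]\times X,\\
u(0)=u_0.
\end{array}
\right.
\end{equation}
Here $\mu\in\mathbb C$, and $X$ is either $\R^3$ or a rectangular torus $\T^d=\prod_{j=1}^d\R/\ell_j\Z$ with $d\in\{2,3\}$ and arbitrary periods $\ell_j>0$. When $X=\R^3$, the symbol $H^{1/2}$ always stands for the homogeneous space $\dot H^{1/2}(\R^3)$, which contains the inhomogeneous one. We write $\|\cdot\|_p$ for the norm of $L^p(X)$ and $\la\cdot,\cdot\ra$ for the inner product of $L^2(X)$.

Local solutions of \eqref{eq:problem} have been constructed in $H^s$ for $s>0$ on $\T^2$, and for $s\ge1/2$ on $\T^3$ and $\R^3$; see \cite{CW,Bourgain,BD,KV,Lee}. These constructions give uniqueness among functions for which an additional space-time norm is finite. Uniqueness is called \emph{unconditional} when this restriction can be dropped. For the cubic term to be a distribution one needs $H^s\subset L^3_{\rm loc}$, that is,
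\begin{equation*}
s\ge d/6 .
\end{equation*}
For $d=3$ this is also the exponent fixed by scaling. Two obstacles appear at this regularity.
\begin{enumerate}
\item \textbf{An integrable source.} All that is known of $|u|^2u$ is that it lies in $L^\infty_tL^1_x$. No Strichartz estimate accepts such a source without a loss of derivatives.
\item \textbf{Weak dispersion.} On a torus, a wave of frequency $N$ obeys the Euclidean dispersive estimate only up to time $1/N$. The Strichartz estimates on longer intervals have a much smaller range of exponents than on $\R^d$.
\end{enumerate}

For the cubic equation on $\R^d$, the results of Kato \cite{Kato}, Furioli and Terraneo \cite{FT}, Rogers \cite{Rogers}, Win and Tsutsumi \cite{WT}, and Han and Fang \cite{HF} cover $s\ge1/6$ for $d=1$, $s\ge1/3$ for $d=2$, and $s>1/2$ for $d=3$. On the circle, Guo, Kwon and Oh \cite{GKO} reached $s=1/6$ by normal forms. Herr and Sohinger \cite{HS} obtained $s>7/12$ on $\T^2$ and $s>4/5$ on $\T^3$, and Kishimoto \cite{Kishimoto} lowered these thresholds, on square tori, to $s>2/5$ and $s>3/4$. For $d\ge4$, uniqueness is known at the scaling-critical exponent; see \cite{CH,CSZ}, and the recent paper \cite{CHS} for weak solutions of the defocusing energy-critical equation. To our knowledge, the following cases were left open:
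\begin{equation*}
\T^2\ \text{ with }\ \tfrac13\le s\le\tfrac25,\qquad
\T^3\ \text{ with }\ \tfrac12\le s\le\tfrac34,\qquad
\R^3\ \text{ with }\ s=\tfrac12 .
\end{equation*}
We settle all three.

The strategy comes from the work of Liu, Meng and Sun \cite{LMS} on the sub-quintic damped wave equation. They prove that the space-time bound needed for uniqueness holds for every weak solution. They start from a Besov norm of negative order supplied by Sobolev embedding, split off a small part of the potential, and climb a ladder of Besov norms on which each rung gains some regularity. As they point out, this gain vanishes at the critical exponent. We keep their plan, but change the quantity that increases: our rungs all have the same regularity, and what grows is the length of the time interval attached to each frequency.

\subsection*{The case $d=2$}
Let $u_N$ be the dyadic block of $u$ at frequency $N$. The bound on the source in $L^\infty_tL^1_x$ shows that $u_N$ stays close to a free wave on intervals of length $\Lambda N^{-6/5}$, if $\Lambda$ is small. We then try to double $\Lambda$. On an interval adapted to $N$, a block of frequency $M>N$ has to be restarted about $(M/N)^{6/5}$ times, which costs a factor $(M/N)^{3/10}$ in $L^4_t$. However, when $M\gg N$, such a block acts on frequency $N$ only together with a second block of comparable frequency. Each of the two brings a factor $M^{-\beta}$ with $\beta>3/10$. The loss is therefore summable, and $\Lambda$ can be doubled indefinitely.

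\subsection*{The critical case $d=3$}
Here the direct bound gives only intervals of length $\Lambda N^{-2}$. The cost of restarting becomes $(M/N)^{1/2}$, which the regularity no longer beats. We need a separate estimate for the high frequencies before the ladder can be used.

\medskip
\noindent\textbf{Main ingredients of the critical case.}
\begin{enumerate}
\item \textit{The source is linear in a Besov norm of negative order.} If two factors of $|u|^2u$ are measured in $H^{1/2}$, the third can be measured in $B^{-11/20}_{20/3,\infty}$, with suitable weights on its blocks; see Proposition~\ref{prop_negative}.
\item \textit{The supremum over frequencies can be kept inside the time norm.} For times below $1/N$, the Duhamel integral of each block is dominated by one Hardy--Littlewood maximal function. No sum over frequencies has to be taken. This yields a first gain at high frequencies; see Proposition~\ref{prop_tail}.
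\item \textit{Two ladders then suffice.} The first leads from the time scale $N^{-2}$ to $N^{-6/5}$. The second, which is the one used for $d=2$, leads from $N^{-6/5}$ to a fixed time.
\end{enumerate}

Several of our tools are borrowed. Strichartz estimates on frequency-dependent intervals appear in \cite{BGT,KT,IKT} and were applied to unconditional uniqueness in \cite{MT}. The recursion between frequencies is reminiscent of Dodson's long-time Strichartz estimates \cite{Dodson}. The decomposition into Galilean cubes is taken from \cite{Bourgain,HTT,KV}. Besov spaces of negative order were used for Kato's problem in \cite{FT,WT,HF}, and Proposition~\ref{prop_negative} is a weighted relative of the refined Sobolev inequality of \cite{GMO}.

Weak solutions are defined in Definition~\ref{def_weak}. Our basic result is the following.

\begin{thm}[A priori estimate]\label{thm_apriori}
Let $u\in L^\infty(0,T_0;H^{d/6})$ be a weak solution of \eqref{eq:problem}. If $d=3$, assume also that $u\in C([0,T_0];H^{1/2})$. Then
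\begin{equation}\label{eq:apriori}
\sum_N N^{2\beta}\|u_N\|_{L^4(0,T_0;L^r(X))}^2<\infty,
\end{equation}
where $(\beta,r)=(\frac{31}{100},4)$ for $d=2$ and $(\beta,r)=(\frac25,\frac{10}3)$ for $d=3$.
\end{thm}

For $d=3$ the norm in \eqref{eq:apriori} is scale invariant.

\subsection*{\textbf{Unconditional uniqueness}}
The proof of Theorem~\ref{thm_apriori} controls a somewhat stronger norm, in which the equation for the difference of two solutions is a contraction.

\begin{thm}[Uniqueness]\label{thm_uniq}
Two weak solutions of \eqref{eq:problem} with the same initial value coincide if both belong to one of the following classes:
\begin{itemize}
\item[(i)] $L^\infty(0,T_0;H^{1/3}(\T^2))$;
\item[(ii)] $C([0,T_0];H^{1/2}(\T^3))$;
\item[(iii)] $C([0,T_0];\dot H^{1/2}(\R^3))$.
\end{itemize}
\end{thm}

A weak solution that is bounded in $H^s$ with $s>1/2$ is continuous in $H^{1/2}$, so (ii) and (iii) contain uniqueness in $L^\infty(0,T_0;H^s)$ for all $s>1/2$. Together with the existence results quoted above, the theorem gives unconditional local well-posedness for every $s\ge d/6$. We do not decide whether continuity in time can be omitted for large solutions when $d=3$ and $s=1/2$; see Remark~\ref{rem_end}.

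Section~\ref{sec:spaces} introduces the norms and proves two product rules. Section~\ref{sec:strichartz} contains the linear estimates and a trilinear estimate that tolerates a loss at high frequencies. Theorems~\ref{thm_apriori} and~\ref{thm_uniq} are proved in Section~\ref{sec:wp}.

We write $A\lesssim B$ for $A\le CB$, where $C$ depends only on $X$, $\mu$ and the fixed cut-off functions. The constants $C_0$ and $C_1$ are of the same kind and are fixed once and for all.

\section{Function spaces}\label{sec:spaces}

\subsection{Dyadic blocks}
Fix a real radial function $\varphi\in C_c^\infty(\R^d)$ that equals $1$ for $|\xi|\le1$ and $0$ for $|\xi|\ge2$. The letters $K,L,M,N$ denote dyadic numbers. They range over $2^{\Z}$ when $X=\R^3$, and over $\{1,2,4,\dots\}$ when $X$ is a torus. Let $P_N$ be the multiplier with symbol $\varphi(\xi/N)-\varphi(2\xi/N)$, except that on a torus $P_1$ has symbol $\varphi(\xi)$. We put $f_N=P_Nf$.

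The $P_N$ are uniformly bounded on each $L^p(X)$. If $\widehat f$ is supported in a ball of radius $O(L)$, with any centre, we have Bernstein's inequality
\begin{equation*}
\|f\|_{p_2}\lesssim L^{d(1/p_1-1/p_2)}\|f\|_{p_1},\qquad 1\le p_1\le p_2\le\infty .
\end{equation*}

Suppose that $M_1\ge M_2\ge M_3$ and $P_K(f_{M_1}g_{M_2}h_{M_3})\ne0$. Comparing Fourier supports, we find that one of the following holds:
\begin{equation}\label{eq:AB}
{\rm(A)}\quad K/8\le M_1\le 8K;\qquad\qquad
{\rm(B)}\quad M_1\ge16K\ \text{ and }\ M_2\ge M_1/8 .
\end{equation}

\subsection{Norms adapted to cubes}
The exponents below are fixed for the rest of the paper.
\begin{equation}\label{eq:exponents}
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccc}
 & r & \sigma & s & \beta=s-\sigma & \alpha=d(\frac4r-1)\\ \hline
d=2 & 4 & \frac1{100} & \frac8{25} & \frac{31}{100} & 0\\
d=3 & \frac{10}3 & \frac1{10} & \frac12 & \frac25 & \frac35
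\end{array}
\qquad\qquad \gamma=\tfrac3{10}.
\end{equation}
In both dimensions $\gamma<\beta$. For $d=2$ we have $s<1/3$.

Choose a real even function $\chi\in C_c^\infty((-1,1)^d)$ with $\sum_{j\in\Z^d}\chi(\xi-j)=1$. Let $Q_{L,j}$ be the multiplier with symbol $\chi(\xi/L-j)$, and set
\begin{equation*}
\|f\|_{E_L}=L^{-\sigma}\Big(\sum_{j\in\Z^d}\|Q_{L,j}f\|_r^2\Big)^{1/2}.
\end{equation*}
This norm is unchanged by complex conjugation, and $\|f_K\|_{E_L}\lesssim\|f\|_{E_L}$.

\begin{lemma}\label{lem_E}
For all $K$ and $L$,
\begin{equation*}
\|f_K\|_r\lesssim K^\sigma\|f_K\|_{E_K},\qquad
\|f\|_{E_L}\lesssim L^{1/2}\|f\|_2,\qquad
\|f_K\|_{E_L}\lesssim K^{1/2}\|f_K\|_2 .
\end{equation*}
\end{lemma}
\begin{proof}
If $L\ge K$, then $Q_{L,j}f_K\ne0$ for a bounded number of $j$. This gives the first bound. The number $d(\frac12-\frac1r)-\sigma$ equals $\frac12$ for $d=3$ and is smaller for $d=2$. Hence the second bound follows from Bernstein's inequality and $\sum_j\|Q_{L,j}f\|_2^2\lesssim\|f\|_2^2$. It implies the third when $L\le K$. When $L>K$ we have $\|f_K\|_{E_L}\lesssim K^{-\sigma}\|f_K\|_r$, and we apply Bernstein's inequality again.
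\end{proof}

For a time interval $I$ and a function $f$ on $I\times X$, let
\begin{equation*}
\|f\|_{S(I)}=\sup_L\|f\|_{L^4(I;E_L)},\qquad
z_M(f)=M^s\|f_M\|_{S(I)},\qquad
y_M(f)=M^\beta\|f_M\|_{L^4(I;L^r)} .
\end{equation*}
By Lemma~\ref{lem_E}, there is $C_0\ge1$ such that
\begin{equation}\label{eq:yz}
y_M(f)\le C_0z_M(f),\qquad
z_M(f)\lesssim |I|^{1/4}M^{1/2}\,M^s\|f_M\|_{L^\infty(I;L^2)} .
\end{equation}
We measure the frequencies below and above $N$ by
\begin{equation*}
Z_N(f;I)=\Big(\sum_{K\le N}z_K(f)^2\Big)^{1/2},\qquad
Y_N(f;I)=\sup_{M>N}\Big(\frac NM\Big)^{\gamma}y_M(f),
\end{equation*}
and we put $Z_\infty=\sup_NZ_N$. If $I$ is a finite union of intervals $I_k$, then $Z_N(f;I)\le\sum_kZ_N(f;I_k)$.

\subsection{Product rules}
The first rule will be used on long time intervals.

\begin{prop}\label{prop_product}
Let $M_1\ge M_2\ge M_3$, $G=P_K(f_{M_1}g_{M_2}h_{M_3})$ and $v\in L^2(X)$. Then
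\begin{align}
|\la G,v\ra|&\lesssim M_2^{2\sigma}M_3^{\alpha}\,\|f_{M_1}\|_{E_{M_2}}\|g_{M_2}\|_r\|h_{M_3}\|_r\,\|v\|_{E_{M_2}},\label{eq:prodA}\\
|\la G,v\ra|&\lesssim K^{\sigma}\min\{K,M_3\}^{\alpha}\,\|f_{M_1}\|_r\|g_{M_2}\|_r\|h_{M_3}\|_r\,\|v\|_{E_K}.\label{eq:prodB}
\end{align}
\end{prop}
\begin{proof}
Define $\tilde r\ge r$ by $3/r+1/\tilde r=1$. At frequency $L$, Bernstein's inequality from $L^r$ to $L^{\tilde r}$ costs $L^\alpha$. The Fourier transform of $g_{M_2}h_{M_3}$ is supported in $|\xi|\le4M_2$, so
\begin{equation*}
\la G,v\ra=\sum_{|j-j'|_\infty\le6}\int_X (Q_{M_2,j}f_{M_1})\,g_{M_2}h_{M_3}\,\overline{Q_{M_2,j'}v_K}\,\td x .
\end{equation*}
We place $h_{M_3}$ in $L^{\tilde r}$ and the other factors in $L^r$, and apply the Cauchy--Schwarz inequality in $j$. This proves \eqref{eq:prodA}. For \eqref{eq:prodB}, apply H\"older's inequality directly to $\int f_{M_1}g_{M_2}h_{M_3}\overline{v_K}\,\td x$. Place whichever of $v_K$ and $h_{M_3}$ has the lower frequency in $L^{\tilde r}$, and use Lemma~\ref{lem_E} for $v_K$.
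\end{proof}

The second rule concerns $d=3$ only. Put $\rho=20/3$ and, for $f\in H^{1/2}$,
\begin{equation}\label{eq:ac}
c_M=M^{1/2}\|f_M\|_2,\qquad a_M=M^{3/\rho-1}\|f_M\|_\rho=M^{-11/20}\|f_M\|_\rho .
\end{equation}
Then $\|c\|_{\ell^2}$ is comparable to $\|f\|_{H^{1/2}}$, and Bernstein's inequality gives
\begin{equation}\label{eq:ac2}
a_M\lesssim c_M,\qquad \|f_M\|_\infty\lesssim Ma_M .
\end{equation}

\begin{prop}\label{prop_negative}
Let $d=3$, and let $(\omega_M)$ be a positive sequence such that
\begin{equation}\label{eq:weight}
\omega_{M'}\le\omega_M\le(M/M')^{9/10}\omega_{M'}\qquad\text{for }M'\le M .
\end{equation}
Put $A=\sup_M\omega_Ma_M$. Then, for every $K$,
\begin{equation*}
\omega_KK^{-3/\rho}\|P_K(|f|^2f)\|_{\rho'}\lesssim\Big(\sum_{M\ge K/8}c_M^2\Big)^{1/2}\|c\|_{\ell^2}\,A .
\end{equation*}
\end{prop}
\begin{proof}
The series $\sum_Mf_M$ converges in $H^{1/2}\subset L^3$, so we may expand the product. Conjugates play no role, and it suffices to sum the terms $G=P_K(f_{M_1}f_{M_2}f_{M_3})$ with $M_1\ge M_2\ge M_3$. In both cases of \eqref{eq:AB} we have $M_1\ge K/8$, and therefore
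\begin{equation}\label{eq:wa}
\omega_Ka_{M_3}\lesssim\omega_{M_1}a_{M_3}\le(M_1/M_3)^{9/10}A .
\end{equation}

In case (A), let $1/p=1/2-1/\rho$. Then $\|f_{M_2}\|_p\lesssim M_2^{3/\rho-1/2}c_{M_2}$, and
\begin{equation*}
K^{-3/\rho}\|G\|_{\rho'}\lesssim K^{-3/\rho}\|f_{M_1}\|_2\|f_{M_2}\|_p\|f_{M_3}\|_\infty
\lesssim c_{M_1}c_{M_2}\Big(\frac{M_2}{M_1}\Big)^{19/20}\frac{M_3}{M_2}\,a_{M_3}.
\end{equation*}
By \eqref{eq:wa}, this term contributes at most a constant times
\begin{equation*}
c_{M_1}\|c\|_{\ell^2}(M_2/M_1)^{1/20}(M_3/M_2)^{1/10}A .
\end{equation*}
The sums over $M_3$ and $M_2$ are geometric, and $M_1$ takes at most seven values.

In case (B), Bernstein's inequality from $L^1$ to $L^{\rho'}$ gives
\begin{equation*}
K^{-3/\rho}\|G\|_{\rho'}\lesssim\|f_{M_1}\|_2\|f_{M_2}\|_2\|f_{M_3}\|_\infty\lesssim c_{M_1}c_{M_2}\frac{M_3}{M_1}\,a_{M_3}.
\end{equation*}
By \eqref{eq:wa}, the contribution is at most a constant times $c_{M_1}c_{M_2}(M_3/M_1)^{1/10}A$. We sum over $M_3$, and then apply the Cauchy--Schwarz inequality to the sum over $M_1/8\le M_2\le M_1$.
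\end{proof}

\section{Strichartz estimates}\label{sec:strichartz}

The only deep result that we need is the following theorem. It rests on the decoupling theorem of Bourgain and Demeter \cite{BD}.

\begin{thm}[{Killip and Visan \cite[Theorem 1.1]{KV}}]\label{thm_KV}
Let $\T^d$ be a rectangular torus, $p>2(d+2)/d$ and $L\ge1$. If $\widehat f$ is supported in $|\xi|\le L$, then
\begin{equation*}
\|e^{it\Delta}f\|_{L^p([0,1]\times\T^d)}\le C(p,\T^d)\,L^{\frac d2-\frac{d+2}p}\|f\|_2 .
\end{equation*}
\end{thm}

\begin{cor}\label{cor_hom}
If $|I|\le1$, then $\|e^{it\Delta}f\|_{S(I)}\lesssim\|f\|_2$.
\end{cor}
\begin{proof}
We claim that
\begin{equation}\label{eq:cube}
\|e^{it\Delta}f\|_{L^4(I;L^r)}\lesssim L^\sigma\|f\|_2
\end{equation}
whenever $\widehat f$ is supported in a ball of radius $O(L)$. By the Galilean identity
\begin{equation*}
e^{it\Delta}(e^{i\xi_0\cdot x}f)(x)=e^{i\xi_0\cdot x-it|\xi_0|^2}(e^{it\Delta}f)(x-2t\xi_0),
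\end{equation*}
with $\xi_0$ in the dual lattice if $X$ is a torus, we may centre the ball at the origin.

On $\T^2$, apply Theorem~\ref{thm_KV} with $1-4/p=\sigma$, and then H\"older's inequality. On $\T^3$, the theorem with $p=18/5$ gives the factor $L^{1/9}$, and
\begin{equation*}
\|w\|_{L^4_tL^{10/3}_x}\le\|w\|_{L^{18/5}_{t,x}}^{9/10}\|w\|_{L^\infty_tL^2_x}^{1/10}.
\end{equation*}
On $\R^3$, use the classical estimate $\|e^{it\Delta}f\|_{L^4(\R;L^3)}\lesssim\|f\|_2$ (see \cite{Cazenave}) and Bernstein's inequality. This proves \eqref{eq:cube}. Now Minkowski's inequality gives
\begin{equation*}
\|e^{it\Delta}f\|_{L^4(I;E_L)}^2\le L^{-2\sigma}\sum_j\|e^{it\Delta}Q_{L,j}f\|_{L^4(I;L^r)}^2\lesssim\|f\|_2^2 .\qedhere
\end{equation*}
\end{proof}

Let $t_I$ denote the left endpoint of $I$, and put
\begin{equation*}
\D_IG(t)=\int_{t_I}^te^{i(t-t')\Delta}G(t')\,\td t' .
\end{equation*}
The next lemma is an instance of the Christ--Kiselev argument \cite{CK}.

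\begin{lemma}\label{lem_inhom}
Let $|I|\le1$ and $G\in L^1(I;L^2)$. Suppose that, for some $L$ and some $\kappa\in L^{4/3}(I)$,
\begin{equation*}
|\la G(t),v\ra|\le\kappa(t)\|v\|_{E_L}\qquad\text{for almost every }t\text{ and all }v\in L^2(X).
\end{equation*}
Then $\|\D_IG\|_{S(I)}\lesssim\|\kappa\|_{L^{4/3}(I)}$.
\end{lemma}
\begin{proof}
We may assume that $\kappa>0$ and $\|\kappa\|_{L^{4/3}(I)}=1$. For an interval $J\subset I$, put $G_J=\int_Je^{-it'\Delta}G(t')\,\td t'$. Testing against $v\in L^2$ and using Corollary~\ref{cor_hom}, we get $\|G_J\|_2\lesssim\|\kappa\|_{L^{4/3}(J)}$.

For $n\ge1$, divide $I$ into consecutive intervals $J_{n,1},\dots,J_{n,2^n}$, on each of which $\kappa^{4/3}$ has integral $2^{-n}$. Up to a null set, $\{(t',t)\in I^2:t'<t\}$ is the disjoint union of the rectangles $J_{n,2k-1}\times J_{n,2k}$. Hence, for almost every $t$,
\begin{equation*}
\D_IG(t)=\sum_{n\ge1}\sum_{k=1}^{2^{n-1}}\mathbf 1_{J_{n,2k}}(t)\,e^{it\Delta}G_{J_{n,2k-1}} .
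\end{equation*}
The series converges in $L^2$, and so in every $E_{L'}$ by Lemma~\ref{lem_E}. For fixed $n$, the terms have disjoint supports in time. By Corollary~\ref{cor_hom}, their sum has norm $O(2^{n/4}2^{-3n/4})$ in $L^4(I;E_{L'})$, uniformly in $L'$. It remains to sum over $n$.
\end{proof}

We come to the trilinear estimate. Its point is that the frequencies above $8N$ enter only through $Y_N$, which allows them to grow.

\begin{prop}\label{prop_tri}
There is a constant $C_1$ such that, for $|I|\le1$, all $N$, and all $f,g,h\in L^\infty(I;H^{d/6})$,
\begin{equation*}
Z_N(\D_I(fgh);I)\le C_1[f]_N[g]_N[h]_N,\qquad\text{where}\quad [f]_N=Z_{8N}(f;I)+Y_N(f;I).
\end{equation*}
\end{prop}
\begin{proof}
Fix $K\le N$. Since $H^{d/6}\subset L^3$, the dyadic expansion of $fgh$ converges in $L^1(I;L^1)$. The expansion of $\D_IP_K(fgh)$ therefore converges in $C(I;L^2)$, and in $S(I)$ by Lemma~\ref{lem_E}. By symmetry, it suffices to sum the quantities
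\begin{equation*}
b=K^s\|\D_IP_K(f_{M_1}g_{M_2}h_{M_3})\|_{S(I)},\qquad M_1\ge M_2\ge M_3,
\end{equation*}
over $M_1,M_2,M_3$, and to take the $\ell^2$ norm of the result over $K\le N$.

\emph{Case} (A). Lemma~\ref{lem_inhom}, \eqref{eq:prodA} and H\"older's inequality in time give
\begin{equation*}
b\lesssim M_2^{2\sigma-\beta}M_3^{\alpha-\beta}\,z_{M_1}(f)y_{M_2}(g)y_{M_3}(h)
\lesssim\Big(\frac{M_3}{M_2}\Big)^{1/5}z_{M_1}(f)z_{M_2}(g)z_{M_3}(h).
\end{equation*}
Indeed, the pair $(2\sigma-\beta,\alpha-\beta)$ equals $(-\frac15,\frac15)$ for $d=3$. For $d=2$ it equals $(-\frac{29}{100},-\frac{31}{100})$, and all frequencies are at least $1$. In this case $M_1,M_2,M_3\le8N$. By Schur's test, the sum over $M_2$ and $M_3$ is $O(z_{M_1}(f)[g]_N[h]_N)$. Since $K/8\le M_1\le8K$, the required bound follows.

\emph{Case} (B). Using \eqref{eq:prodB} instead, we obtain
\begin{equation*}
b\lesssim\Big(\frac K{M_1}\Big)^{2\beta}W(K,M_3)\,y_{M_1}(f)y_{M_2}(g)y_{M_3}(h),
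\end{equation*}
where $W(K,M)=K^{s+\sigma-2\beta}\min\{K,M\}^\alpha M^{-\beta}$. By \eqref{eq:exponents},
\begin{equation*}
W(K,M)\le M^{-\beta}\quad(d=2),\qquad
W(K,M)=\min\{(M/K)^{1/5},(K/M)^{\beta}\}\quad(d=3).
\end{equation*}
For every $M$ we have $y_M(h)\lesssim\max\{1,(M/N)^\gamma\}[h]_N$, and likewise for $g$. As $K\le N$ and $\gamma<\beta$, it follows that
\begin{equation*}
\sum_{M_3}W(K,M_3)y_{M_3}(h)\lesssim[h]_N,\qquad
\sum_{M_1/8\le M_2\le M_1}y_{M_2}(g)\lesssim\max\{1,(M_1/N)^\gamma\}[g]_N .
\end{equation*}
Thus the sum of the terms $b$ is at most a constant times $[g]_N[h]_N$ times
\begin{equation*}
\sum_{K<M_1\le N}\Big(\frac K{M_1}\Big)^{2\beta}z_{M_1}(f)
+Y_N(f;I)\sum_{M_1>N}\Big(\frac K{M_1}\Big)^{2\beta}\Big(\frac{M_1}N\Big)^{2\gamma}.
\end{equation*}
The first term has $\ell^2$ norm $O(Z_N(f;I))$, by Schur's test. The second is $O((K/N)^{2\beta}Y_N(f;I))$, again because $\gamma<\beta$, and this is square summable over $K\le N$.
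\end{proof}

Finally, we record the short-time dispersive estimate in dimension three; compare \cite{BGT}. Recall that $\rho=20/3$, and put $q=16/7$.

\begin{lemma}\label{lem_disp}
Let $d=3$ and $M\ge1$. If $|t|\le1/M$ and $J$ is an interval with $|J|\le1/M$, then
\begin{align}
\|e^{it\Delta}f_M\|_\rho&\lesssim M^{21/10}(1+M^2|t|)^{-21/20}\|f_M\|_{\rho'},\label{eq:disp}\\
\|e^{it\Delta}f_M\|_{L^q(J;L^\rho)}&\lesssim M^{7/40}\|f_M\|_2 .\label{eq:shortstr}
\end{align}
\end{lemma}
\begin{proof}
Let $\widetilde P$ have symbol $\varphi(\xi/(2M))$, so that $\widetilde Pf_M=f_M$. On $\R^3$, the kernel $k$ of $e^{it\Delta}\widetilde P$ satisfies
\begin{equation*}
|k(t,x)|\lesssim M^3(1+M^2|t|)^{-3/2}\Big(1+\frac{|x|}{M^{-1}+M|t|}\Big)^{-4}.
\end{equation*}
This is the usual dispersive bound where $|x|\lesssim M^{-1}+M|t|$, and it follows by integration by parts elsewhere. On $\T^3$ the kernel is the periodisation of $k$, and $M^{-1}+M|t|\le2$. In both cases, therefore, $e^{it\Delta}\widetilde P$ maps $L^1$ to $L^\infty$ with norm $O(M^3(1+M^2|t|)^{-3/2})$. Interpolation with the $L^2$ bound, using $1-2/\rho=7/10$, gives \eqref{eq:disp}.

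The same operator bound holds for $e^{it\Delta}\widetilde P^2$. The function $M^{21/10}(1+M^2|t|)^{-21/20}$ has norm $O(M^{7/20})$ in $L^{q/2}(\R)$. Hence \eqref{eq:shortstr} follows from Young's inequality and the $TT^*$ argument.
\end{proof}

\section{Unconditional uniqueness of weak solutions}\label{sec:wp}

\begin{Def}\label{def_weak}
A weak solution of \eqref{eq:problem} is a function $u\in L^\infty(0,T_0;H^{d/6})$ that satisfies the equation in the sense of distributions on $(0,T_0)\times X$, and such that $u(t)\rightharpoonup u_0$ in $H^{d/6}$ as $t\to0^+$.
\end{Def}

\begin{remark}\label{rem_weak}
Since $|u|^2u\in L^\infty(0,T_0;L^1)$, the equation gives $u_t\in L^\infty(0,T_0;H^{-2})$. Thus $u$ has a representative that is weakly continuous in $H^{d/6}$, and we always use it. Each block $u_K$ is Lipschitz with values in $L^2$. On every interval $I\subset[0,T_0]$,
\begin{equation}\label{eq:duhamel}
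u_K(t)=e^{i(t-t_I)\Delta}u_K(t_I)-i\mu\,\D_IP_K(|u|^2u)(t).
\end{equation}
For $d=2$, interpolation shows that $u\in C([0,T_0];H^s)$, because $s<1/3$.
\end{remark}

From now on $u$ is as in Theorem~\ref{thm_apriori}, and $R=1+\sup_t\|u(t)\|_{H^{d/6}}$. In both dimensions the orbit of $u$ is compact in $H^s$. Hence, for every $\eps>0$, there is a dyadic $N_0\ge1$ with
\begin{equation}\label{eq:tight}
\sup_{0\le t\le T_0}\sum_{M\ge N_0/8}M^{2s}\|u_M(t)\|_2^2\le\eps^2 .
\end{equation}

\begin{lemma}\label{lem_free}
For every $\eta>0$ there is $T\in(0,1]$ such that
\begin{equation*}
Z_\infty\big(e^{i(t-t_I)\Delta}u(t_I);I\big)\le\eta/2\qquad\text{whenever }I\subset[0,T_0],\ |I|\le T .
\end{equation*}
\end{lemma}
\begin{proof}
Use Corollary~\ref{cor_hom} and \eqref{eq:tight} for the frequencies $K\ge N_0$, and \eqref{eq:yz} for $K<N_0$. The left-hand side is then $O(\eps+T^{1/4}N_0^{1/2}R)$. Choose $\eps$ first and $T$ afterwards.
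\end{proof}

\subsection{The high frequencies in dimension three}

\begin{prop}\label{prop_tail}
Let $d=3$. For every $\eta>0$ there is $T\in(0,1]$ such that $Y_N(u;I)\le\eta$ for all $N$ and all $I\subset[0,T_0]$ with $|I|\le\min\{T,1/N\}$.
\end{prop}
\begin{proof}
Let $\eps>0$, and take $N_0$ from \eqref{eq:tight}. Fix $N$ and $I$. Define $a_M(t)$ and $c_M(t)$ by \eqref{eq:ac} with $f=u(t)$. For a parameter $B>0$, put
\begin{equation*}
\omega_M=\min\Big\{B,\ N^{7/8}\Big(\frac MN\Big)^{9/10},\ N^{7/8}\Big(\frac MN\Big)^{7/20}\Big\},\qquad
A(t)=\sup_M\omega_Ma_M(t).
\end{equation*}
These weights satisfy \eqref{eq:weight} and $\omega_M\le M^{7/8}$. By \eqref{eq:ac2} we have $A\lesssim BR$, so $\|A\|_{L^q(I)}$ is finite. We shall bound it independently of $B$.

For $M<N_0$ we simply have
\begin{equation}\label{eq:low}
\omega_Ma_M(t)\lesssim N_0R .
\end{equation}
Let $M\ge N_0$. Divide $I$ into at most $1+M/N$ intervals $J$ of length at most $1/M$. For $t\in J$, put
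\begin{equation*}
\lambda_M(t)=M^{-11/20}\|e^{i(t-t_J)\Delta}u_M(t_J)\|_\rho .
\end{equation*}
By \eqref{eq:shortstr} and \eqref{eq:tight}, $\|\lambda_M\|_{L^q(J)}\lesssim\eps M^{-7/8}$. Summing the $q$-th powers over $J$, we get
\begin{equation*}
\|\lambda_M\|_{L^q(I)}\lesssim\eps M^{-7/8}(1+M/N)^{7/16}.
\end{equation*}
Since $\frac9{10}>\frac78$ and $\frac7{20}<\frac7{16}$, it follows that
\begin{equation}\label{eq:linear}
\sum_{M\ge N_0}\omega_M\|\lambda_M\|_{L^q(I)}\lesssim
\eps\sum_{M\le N}\Big(\frac MN\Big)^{\frac9{10}-\frac78}+\eps\sum_{M>N}\Big(\frac MN\Big)^{\frac7{20}-\frac7{16}}\lesssim\eps .
\end{equation}

Next, Proposition~\ref{prop_negative} and \eqref{eq:tight} give
\begin{equation*}
\omega_M\|P_M(|u|^2u)(t')\|_{\rho'}\lesssim\eps R\,M^{9/20}A(t').
\end{equation*}
We insert this bound and \eqref{eq:disp} into the Duhamel formula \eqref{eq:duhamel} on $J$. The powers of $M$ add up to $-\frac{11}{20}+\frac{21}{10}+\frac9{20}=2$. Hence, for $t\in J$,
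\begin{equation}\label{eq:maximal}
\begin{aligned}
\omega_Ma_M(t)&\le\omega_M\lambda_M(t)+C\eps R\int_J\frac{M^2A(t')}{(1+M^2|t-t'|)^{21/20}}\,\td t'\\
&\le\omega_M\lambda_M(t)+C\eps R\,\mathcal M(\mathbf 1_IA)(t),
\end{aligned}
\end{equation}
where $\mathcal M$ is the Hardy--Littlewood maximal operator on $\R$. The last term does not depend on $M$. Take the supremum over $M$ in \eqref{eq:low} and \eqref{eq:maximal}, and then the $L^q(I)$ norm. By \eqref{eq:linear} and the maximal theorem,
\begin{equation*}
\|A\|_{L^q(I)}\le C\eps+CN_0RT^{1/q}+C\eps R\,\|A\|_{L^q(I)} .
\end{equation*}
Choose $\eps$ so small that $C\eps R\le1/2$, and then $T$ so small that $N_0RT^{1/q}\le\eps$. We obtain $\|A\|_{L^q(I)}\lesssim\eps$. Letting $B\to\infty$, we conclude that, for $M>N$,
\begin{equation*}
\|u_M\|_{L^q(I;L^\rho)}\lesssim\eps M^{11/20}N^{-7/8}(N/M)^{7/20}=\eps M^{-13/40}(M/N)^{21/40}.
\end{equation*}
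Finally, H\"older's inequality gives
\begin{equation*}
\|u_M\|_{L^4(I;L^{10/3})}\le\|u_M\|_{L^q(I;L^\rho)}^{4/7}\|u_M\|_{L^\infty(I;L^2)}^{3/7}
\lesssim\eps^{4/7}R^{3/7}M^{-2/5}(M/N)^{3/10}.
\end{equation*}
Thus $Y_N(u;I)\lesssim\eps^{4/7}R^{3/7}$, and it suffices to take $\eps$ small.
\end{proof}

\subsection{The a priori estimate}
Fix $\eta>0$ so small that
\begin{equation}\label{eq:eta}
|\mu|\,C_1(128+2C_0)^3\eta^2\le\tfrac12 .
\end{equation}
Choose $T\in(0,1]$ as in Lemma~\ref{lem_free} and, if $d=3$, also as in Proposition~\ref{prop_tail}. We call an interval $I\subset[0,T_0]$ \emph{short} if $|I|\le T$. We shall prove that
\begin{equation}\label{eq:goal}
Z_\infty(u;I)\le\eta\qquad\text{for every short interval }I .
\end{equation}
Say that a positive sequence $\tau=(\tau_N)$ is \emph{reached} if $Z_N(u;I)\le\eta$ for every $N$ and every short interval $I$ with $|I|\le\tau_N$. The next lemma is one rung of the ladder.

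\begin{lemma}\label{lem_rung}
Let $\tau$ be reached, and suppose that $\tau_N\le64\tau_{8N}$ for all $N$. Assume also that
\begin{equation}\label{eq:tailhyp}
Y_N(u;I)\le2C_0\eta\qquad\text{for all $N$ and all short $I$ with }|I|\le2\tau_N .
\end{equation}
Then $2\tau$ is reached.
\end{lemma}
\begin{proof}
A short interval $I$ with $|I|\le2\tau_N$ is the union of $128$ short intervals of length at most $\tau_{8N}$. Hence $Z_{8N}(u;I)\le128\eta$. By \eqref{eq:duhamel}, Lemma~\ref{lem_free}, Proposition~\ref{prop_tri} and \eqref{eq:eta},
\begin{equation*}
Z_N(u;I)\le\frac\eta2+|\mu|\,C_1(128+2C_0)^3\eta^3\le\eta .\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_apriori}]
We first show that $(\Lambda N^{-6/5})$ is reached for some $\Lambda>0$.

Let $d=2$. By Bernstein's inequality and Lemma~\ref{lem_E},
\begin{equation*}
|\la P_K(|u|^2u),v\ra|\le\|u\|_3^3\|v_K\|_\infty\lesssim R^3K^{1/2+\sigma}\|v\|_{E_K}.
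\end{equation*}
We have $s+\frac12+\sigma=\frac{83}{100}<\frac9{10}$. If $I$ is short and $|I|\le\Lambda N^{-6/5}$, then \eqref{eq:duhamel} and Lemmas~\ref{lem_inhom} and~\ref{lem_free} give
\begin{equation*}
Z_N(u;I)\le\frac\eta2+CR^3|I|^{3/4}N^{9/10}\le\frac\eta2+CR^3\Lambda^{3/4}.
\end{equation*}
This is at most $\eta$ when $\Lambda$ is small.

Let $d=3$. Consider the sequences
\begin{equation*}
\tau^k_N=\min\big\{\tfrac12N^{-6/5},\,2^kN^{-2}\big\},\qquad k\in\Z .
\end{equation*}
By \eqref{eq:yz}, $Z_N(u;I)\lesssim R|I|^{1/4}N^{1/2}$, so $\tau^k$ is reached when $k$ is sufficiently negative. Clearly $\tau_N^k\le64\tau_{8N}^k$. A short interval with $|I|\le2\tau_N^k$ has $|I|\le1/N$: for $N\ge1$ this is because $N^{-6/5}\le1/N$, and for $N<1$ because $T\le1$. Hence \eqref{eq:tailhyp} holds, by Proposition~\ref{prop_tail}. Since $\tau^{k+1}\le2\tau^k$, Lemma~\ref{lem_rung} and induction show that every $\tau^k$ is reached. For each fixed $N$ we have $\tau^k_N=\frac12N^{-6/5}$ when $k$ is large. Therefore $(\frac12N^{-6/5})$ is reached.

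Now let $d$ be $2$ or $3$, and suppose that $\tau_N=\Lambda N^{-6/5}$ is reached for some $\Lambda>0$. Let $I$ be short with $|I|\le2\tau_N$, and let $M>N$. Then $I$ is the union of at most $3(M/N)^{6/5}$ short intervals $J$ with $|J|\le\tau_M$. On each of them, \eqref{eq:yz} gives
\begin{equation*}
M^\beta\|u_M\|_{L^4(J;L^r)}\le C_0Z_M(u;J)\le C_0\eta .
\end{equation*}
Summing the fourth powers, we obtain
\begin{equation*}
M^\beta\|u_M\|_{L^4(I;L^r)}\le3^{1/4}C_0\eta\,(M/N)^{3/10}.
\end{equation*}
Thus \eqref{eq:tailhyp} holds, and Lemma~\ref{lem_rung} shows that $(2\Lambda N^{-6/5})$ is reached. Neither $\eta$ nor $T$ has changed, so the step can be repeated, and $(\Lambda N^{-6/5})$ is reached for every $\Lambda$.

For a given $N$, take $\Lambda\ge N^{6/5}$. Then $Z_N(u;I)\le\eta$ on every short interval. Letting $N\to\infty$ proves \eqref{eq:goal}. Finally, \eqref{eq:apriori} follows from \eqref{eq:goal} and \eqref{eq:yz}, because $[0,T_0]$ is a finite union of short intervals.
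\end{proof}

\subsection{Uniqueness}

\begin{proof}[Proof of Theorem~\ref{thm_uniq}]
Let $u$ and $v$ be the two solutions. Choose $T$ so that \eqref{eq:goal} holds for both. Let $I$ be a short interval with $u(t_I)=v(t_I)$, and put $w=u-v$. Then $Z_\infty(w;I)\le2\eta$, and \eqref{eq:duhamel} gives
\begin{equation*}
w_K=-i\mu\,\D_IP_K\big(w\bar uu+v\bar wu+v\bar vw\big)\qquad\text{on }I .
\end{equation*}
By \eqref{eq:yz}, we have $[f]_N\le(1+C_0)Z_\infty(f;I)$ for every $f$ and $N$. We apply Proposition~\ref{prop_tri} and let $N\to\infty$. In view of \eqref{eq:eta},
\begin{equation*}
Z_\infty(w;I)\le3|\mu|\,C_1(1+C_0)^3\eta^2\,Z_\infty(w;I)\le\tfrac12Z_\infty(w;I).
\end{equation*}
Hence all blocks of $w$ vanish on $I$, and $u=v$ there. Starting from $t=0$, we cover $[0,T_0]$ in finitely many steps.
\end{proof}

The a priori estimate also justifies the mass identity. Sobolev embedding alone would give the integrability needed for it only in $H^{d/4}$.

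\begin{cor}\label{cor_mass}
Let $X$ be a torus, and let $u$ be as in Theorem~\ref{thm_apriori}. Then $u\in L^4((0,T_0)\times X)$. If $\mu$ is real, then $\|u(t)\|_2=\|u_0\|_2$ for all $t\in[0,T_0]$.
\end{cor}
\begin{proof}
For $d=2$ the first assertion is immediate from \eqref{eq:apriori}. For $d=3$ we also use $\|u_N\|_4\lesssim N^{3/20}\|u_N\|_{10/3}$ and $\frac3{20}<\frac25$. With $\Pi_N=\sum_{K\le N}P_K$, the equation gives
\begin{equation*}
\|\Pi_Nu(t)\|_2^2-\|\Pi_Nu_0\|_2^2=2\operatorname{Im}\int_0^t\!\!\int_X\mu|u|^2u\,\overline{\Pi_N^2u}\,\td x\,\td t' .
\end{equation*}
As $N\to\infty$, we have $\Pi_N^2u\to u$ in $L^4((0,T_0)\times X)$. The right-hand side therefore tends to zero when $\mu$ is real.
\end{proof}

\begin{remark}\label{rem_end}
For $d=3$, continuity in time was used only through \eqref{eq:tight}, and only for one value of $\eps$, determined by $R$. The proof therefore also gives uniqueness among weak solutions whose norm in $L^\infty(0,T_0;H^{1/2})$ is below a fixed constant. For large solutions that are merely bounded in $H^{1/2}$, the last term of \eqref{eq:maximal} cannot be absorbed, and our argument gives no conclusion.
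\end{remark}

\end{document}
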